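\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\GG{\mathfrak G}
\newcommand\HH{\mathfrak H}
\newcommand\msf{\mathfrak m}
\newcommand\psf{\mathsf p}
\newcommand\Prob{\mathsf{Pr}}
\newcommand\Ex{\mathsf E}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Fcal{\mathcal F}
\newcommand\Jcal{\mathcal J}
\newcommand\Kcal{\mathcal K}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}
\newcommand\spec{\operatorname{\sf spec}}
\newcommand\im{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheoremstyle{mythm}{9pt}{9pt}{\slshape}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\newtheoremstyle{mydef}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{mythm}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}
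\theoremstyle{mydef}
\newtheorem{dfn}[equation]{Definition.}

\begin{document}
\title[Absolutely continuous spectrum of lamplighter groups]
{On the absolutely continuous spectrum of lamplighter groups and
non-uniqueness of percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\GG$ be a finitely generated group and $\HH$ a finite group. Lehner,
Neuhauser and Woess proved that symmetric switch--walk--switch random walks on
$\HH\wr\GG$ have pure point spectrum when site percolation on $\GG$ with
parameter $1/|\HH|$ has no infinite cluster. We show that the spectrum has an
absolutely continuous part when there are infinitely many infinite clusters.
This holds for simple random walk on every Cayley graph, and for every finitely
supported symmetric walk unless $\GG$ is a torsion group.

If $\GG$ has infinitely many ends, we obtain a dichotomy for all such walks and
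all lamp groups: either the clusters are finite and the spectrum is pure point,
or there is absolutely continuous spectrum, which contains that of every
induced subgraph of the Cayley graph. The analogous result for bond percolation
yields lamplighter walks with absolutely continuous spectrum over every
finitely generated non-amenable group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Lamplighter random walks}

Let $\GG$ be an infinite group with identity $e$, and let $\mu$ be a symmetric
probability measure on $\GG$ whose support $S$ is a finite generating set. We
assume $e\notin S$; a holding probability would only change the continuous
spectra below by an affine map. We write $X$ for the Cayley graph and $B(x,r)$
for its balls.

Let $\HH$ be a non-trivial finite group with uniform distribution $\nu$. Both
groups embed in the wreath product
$\HH\wr\GG=\bigl(\bigoplus_\GG\HH\bigr)\rtimes\GG$. The
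\emph{switch--walk--switch} random walk has law
$$
\wt\mu=\nu*\mu*\nu\,.
$$
Right convolution by $\wt\mu$ is a self-adjoint operator $R_{\wt\mu}$ on
$\ell^2(\HH\wr\GG)$. Its spectral measure at the identity is the
\emph{Plancherel measure}, which determines the spectral type of $R_{\wt\mu}$.

\subsection{Percolation clusters}

We identify a set $A\subset\GG$ with the subgraph which it induces. Let
$P_A(x,y)=\mu(x^{-1}y)$ for $x,y\in A$, and $P_A(x,y)=0$ otherwise. The norm of
$P_\GG$ on $\ell^2(\GG)$ is the spectral radius $\rho$.

Let $\omega\subset\GG$ be the set of open vertices in Bernoulli site
percolation with parameter $\psf\in(0,1)$, and let $\theta(\psf)$ be the
probability that $e$ lies in an infinite cluster. The \emph{integrated density
of states} $\msf_\psf$ is the expected spectral measure of $P_\omega$ at $e$.
We denote the density of its absolutely continuous part by $f_\psf$.

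{\sc Lehner, Neuhauser and Woess}~\cite{LNW} showed that the Plancherel measure
of $\wt\mu$ is $\msf_{1/|\HH|}$, and that the spectrum is pure point if
$\theta(1/|\HH|)=0$. This extended results of {\sc Grigorchuk and
\.Zuk}~\cite{GZ} and {\sc Dicks and Schick}~\cite{DS} for $\GG=\Z$. They asked
what happens when $\theta(1/|\HH|)>0$.

{\sc Bordenave, Sen and Vir\'ag}~\cite{BSV} found a continuous part for
supercritical percolation on regular trees, and for supercritical bond
percolation on $\Z^2$. Their method bounds the mass of the atoms and does not
determine the type of the remainder. On regular trees, an absolutely continuous
part was obtained for sufficiently large $\psf$, see {\sc Arras and
Bordenave}~\cite{AB} and the references there. The closest result to ours is
due to {\sc Bordiga, Cipolloni and Salvi}~\cite{BCS}. They prove that the
expected spectral measure of a supercritical Galton--Watson tree has an
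absolutely continuous part, with almost everywhere positive density on the
natural interval. This covers simple random walk when $X$ is a tree. Their
proof relies on the distributional fixed point equation for the Green function,
which has no counterpart on a general Cayley graph.

We replace the tree by a hypothesis on percolation. The number of infinite
clusters is almost surely constant and equal to $0$, $1$ or $\infty$. In the
last case one speaks of \emph{non-uniqueness}, and $\GG$ must be non-amenable.
For these facts, and for the mass transport principle, see {\sc Lyons and
Peres}~\cite[Chapters 7 and 8]{LP}.

\subsection{Main results}

For $\im z>0$ let $\Gamma_A(x,y;z)$ be the entries of $(P_A-z)^{-1}$. The set
$$
\Sigma(A)=\{E\in\R:\ 0<\im\Gamma_A(y,y;E+i0)<\infty\ \text{ for some }y\in A\}
$$
is an essential support of the absolutely continuous spectrum of $P_A$.
Changing finitely many vertices of $A$ is a finite rank perturbation, so it
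changes $\Sigma(A)$ only by a null set. Almost everywhere (a.e.) always refers
to Lebesgue measure.

\begin{dfn}\label{def:periodic}
An infinite connected set $A\subset\GG$ is \emph{periodic} if
\begin{itemize}
\item[(i)] the graph $A$ is amenable,
\item[(ii)] its automorphisms which preserve $P_A$ have finitely many orbits, and
\item[(iii)] for each $r$, the pairs of its vertices at distance at most $r$ in
$X$ have bounded distance in $A$.
\end{itemize}
\end{dfn}

\begin{thm}\label{thm:nonunique}
Suppose that site percolation on $X$ with parameter $\psf$ has infinitely many
infinite clusters. Then $f_\psf>0$ a.e.\ on $\Sigma(A)$, for every periodic
set $A$. In particular:
\begin{itemize}
\item[(a)] If $\mu$ is uniform on $S$, then $f_\psf>0$ a.e.\ on
$[-2/|S|\,,\,2/|S|]$.
\item[(b)] If $\mu$ is arbitrary and $\GG$ has an element of infinite order,
then $f_\psf>0$ a.e.\ on a sequence of non-degenerate intervals whose right
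endpoints tend to $\rho$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:ends}
Suppose that $\GG$ has infinitely many ends and that $\theta(\psf)>0$. Then
$\msf_\psf$ has a non-zero absolutely continuous part, and $f_\psf>0$ a.e.\ on
$\Sigma(A)$ for \emph{every} $A\subset\GG$, including $A=\GG$.
\end{thm}

Together with \cite{LNW}, this gives the announced dichotomy.

\begin{cor}\label{cor:dichotomy}
Let $\GG$ have infinitely many ends, and let $\mu$ and $\HH$ be arbitrary. If
$\theta(1/|\HH|)=0$ then $R_{\wt\mu}$ has pure point spectrum. Otherwise it has
absolutely continuous spectrum.
\end{cor}

\begin{cor}\label{cor:free}
Let $\GG$ be a free group of rank at least two, with any $S$ and $\mu$. If
$\theta(1/|\HH|)>0$, then the absolutely continuous part of the Plancherel
measure is equivalent to Lebesgue measure on the whole of $\spec(R_{\wt\mu})$.
\end{cor}

\begin{proof}
The reduced $C^*$-algebra of $\GG$ has no non-trivial projections \cite{PV}, so
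$\spec(P_\GG)$ is an interval. It contains $0$ because $\mu(e)=0$. Hence it
contains the spectrum of every compression $P_A$, and so the support of
$\msf_\psf$. The function $\Gamma_\GG(e,e;z)$ is algebraic \cite{Ao}. Thus the
spectral measure of $P_\GG$ consists of finitely many atoms and a piecewise
analytic density, and $\Sigma(\GG)$ has full measure in $\spec(P_\GG)$. Apply
Theorem~\ref{thm:ends}.
\end{proof}

For simple random walk with respect to free generators,
Corollary~\ref{cor:free} is contained in \cite{BCS}. The next criterion needs
no assumption on ends.

\begin{cor}\label{cor:window}
Let $\mu$ be uniform on $S$. If $\theta(1/|\HH|)>0$ and $|\HH|>|S|\rho$, then
the absolutely continuous spectrum of $R_{\wt\mu}$ contains
$[-2/|S|\,,\,2/|S|]$.
\end{cor}

\begin{proof}
The probability that $e$ is connected to $x$ is at most
$\sum_n(\psf|S|)^nP_\GG^n(e,x)$, which is square summable in $x$ when
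$\psf|S|\rho<1$. With a unique infinite cluster it would be at least
$\theta(\psf)^2$, by the Harris inequality. So Theorem~\ref{thm:nonunique}
applies.
\end{proof}

For example, let $\GG$ be the one-ended group $F_6\times\Z$ with its standard
generators. Here $|S|\rho=2\sqrt{11}+2<9$. Since $X$ contains a tree of degree
$12$, we have $\theta(\psf)>0$ for $\psf>1/11$. Thus $|\HH|=9$ and $|\HH|=10$
are covered.

The theorems are proved in Section~\ref{sec:proofs}. As in \cite{BCS}, we work
at energies where the Green function is real, show by a Fourier estimate that
its law dominates a continuous density, and conclude by spectral averaging. The
Fourier estimate is obtained differently. In the non-uniqueness phase, finite
``junctions'' split the clusters into disjoint infinite arms
(\S\ref{ssec:junctions}). We freeze everything except one vertex in each
junction, which makes the arms independent. Mass transport then produces an
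infinite tree of junctions along which the Green function is a composition of
contractions (\S\ref{ssec:live}), and such compositions have smooth laws
(\S\ref{ssec:cascades}). Finally we attach an arm to a finite graph which
resonates with it (\S\ref{ssec:end}). The junctions and the way in which we
count them go back to {\sc Burton and Keane}~\cite{BK}. Invariant forests in
percolation clusters were used in a similar spirit in \cite{BLPS} and
\cite{LS}.

Section~\ref{sec:bond} treats bond percolation, and Section~\ref{sec:final}
describes what we have not been able to prove.

\section{Proofs of the two theorems}\label{sec:proofs}

\subsection{Green functions at real energies}\label{ssec:green}

We use \emph{finite energy} in the following form. If $\omega'$ is obtained
from $\omega$ by changing the states in a fixed finite set $F$, according to
any measurable and possibly randomized rule, then
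\begin{equation}\label{eq:energy}
\Prob[\omega'\in\cdot\,]\le\min(\psf,1-\psf)^{-|F|}\;\Prob[\omega\in\cdot\,]\,.
\end{equation}
A set is \emph{admissible} if it is a union of components of a set which
differs from $\omega$ in finitely many vertices.

The function $\Gamma_A(x,y;\cdot)$ is a linear combination of Herglotz
functions, so it has finite boundary values a.e. If $x$ and $y$ lie in the same
component of $A$, then it does not vanish at large real $z$, and hence its
boundary values are a.e.\ non-zero. By Fubini's theorem and \eqref{eq:energy},
a.e.\ $E$ has the following property.
\begin{equation}\label{eq:regular}
\parbox{.85\linewidth}{Almost surely, for all admissible $A$ and all $x,y$ in a
common component of $A$, the limit $\Gamma_A(x,y)=\Gamma_A(x,y;E+i0)$ exists
and is finite and non-zero.}
\end{equation}
We call such an $E$ a \emph{real energy} if $\Gamma_\omega(e,e)$ is almost
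surely real. As $\im\Gamma_A$ is a positive semidefinite matrix, all the limits
in \eqref{eq:regular} are then almost surely real.

\begin{lem}\label{lem:tail}
We have $f_\psf(E)>0$ for a.e.\ $E$ which is not a real energy, and for a.e.\
real energy $E$ such that
\begin{equation}\label{eq:tail}
\liminf_{t\to\infty}\;t\,\Prob\bigl[\,|\Gamma_\omega(e,e)|>t\,\bigr]>0\,.
\end{equation}
\end{lem}

\begin{proof}
Write $g(z)=\Gamma_\omega(e,e;z)$. The first claim holds because
$\pi f_\psf(E)\ge\Ex\bigl(\im g(E+i0)\bigr)$ a.e.

For $\eta>0$, the function $g_\eta=g/(1-i\eta g)$ is the Stieltjes transform of
a probability measure. The expectation $\msf^\eta$ of that measure tends weakly
to $\msf_\psf$ as $\eta\to0$. Let $U_c$ be the set of real energies where
$\Prob[\,|g|>t\,]\ge c/t$ for all $t\ge1/c$. For $E\in U_c$ and $\eta\le c$,
$$
\Ex(\im g_\eta)=\Ex\Bigl(\frac{\eta g^2}{1+\eta^2g^2}\Bigr)
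\ge\frac1{2\eta}\,\Prob[\,|g|>1/\eta\,]\ge\frac c2\,.
$$
So $\msf^\eta$ dominates $c/(2\pi)$ times Lebesgue measure on $U_c$, and this
passes to the weak limit.
\end{proof}

The next lemma is deterministic. Its second half is the value distribution
argument of {\sc Breimesser and Pearson}~\cite{BP}.

\begin{lem}\label{lem:dense}
Let $A$ be connected and $w\in A$. For a.e.\ $E\in\Sigma(A)$, the numbers
$1/\Gamma_F(w,w;E)$, where $w\in F\subset A$ and $F$ is finite, are dense
in $\R$.
\end{lem}

\begin{proof}
We may assume that all $\Gamma_A(x,y)$ with $x,y\in A$ are finite and non-zero
at $E$. If $\Gamma_A(w,w)$ is real, then so are all $\Gamma_A(w,y)$. Choosing
$y$ with $\im\Gamma_A(y,y)>0$, we see that
\begin{equation}\label{eq:delete}
\Gamma_{A\setminus\{y\}}(w,w)=\Gamma_A(w,w)-\Gamma_A(w,y)^2/\Gamma_A(y,y)
\end{equation}
has positive imaginary part. It therefore suffices to prove the statement for
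an arbitrary set $A\ni w$ and a.e.\ $E$ with $\im\Gamma_A(w,w)>0$.

Let finite sets $F_n\ni w$ increase to $A$. Let $I$ be a rational interval and
$h(\zeta)$ its harmonic measure in the upper half plane, seen from $\zeta$. The
bounded harmonic functions $h(\Gamma_{F_n}(w,w;z))$ converge to
$h(\Gamma_A(w,w;z))$. So their boundary values
$\mathbf 1_I(\Gamma_{F_n}(w,w;E))$ converge weak$^*$ in $L^\infty(\R)$ to a
function which is positive a.e.\ on $\{\im\Gamma_A(w,w)>0\}$. They cannot all
vanish on a subset of positive measure of that set.
\end{proof}

For an admissible set $L$ and vertices $u,v\notin L$, put
$$
\sigma_L(u,v)=\sum_{y,y'\in L}\mu(u^{-1}y)\,\Gamma_L(y,y')\,\mu(y'^{-1}v)\,.
$$
If $A$ is admissible and $U\subset A$ is finite, the Schur complement formula
says that the restriction of $\Gamma_A$ to $U$ is the inverse of the matrix
$P_U-E-\sigma_{A\setminus U}$ on $U$. This holds at real energies by passage to
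the limit.

\subsection{Junctions and arms}\label{ssec:junctions}

From now on we assume non-uniqueness. Choose $R$ so large that $B=B(e,R)$ meets
$16$ infinite clusters with positive probability, and that $|B(e,R-1)|>16R$.
The latter is possible by non-amenability. There are then vertices
$v_1,\dots,v_{16}$ at distance $R$ from $e$ which, with positive probability,
lie in distinct clusters and start infinite open paths that otherwise avoid
$B$.

Let $Z^0$ be a union of geodesics from $e$ to the $v_i$, one for each $i$.
Choose $b\in B(e,R-1)\setminus Z^0$ adjacent to $Z^0$, and put
$Z^1=Z^0\cup\{b\}$. The $v_i$ are the only vertices of $Z^1$ which can have
neighbours outside $B$.

\begin{dfn}\label{def:junction}
A vertex $x$ is a \emph{junction} if $\omega\cap xB=xZ^\beta$ for some
$\beta\in\{0,1\}$, called the \emph{bit} of $x$, and if the sets
$$
L_{x,i}=\text{the component of }xv_i\text{ in }(\omega\setminus xB)\cup\{xv_i\}\,,
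\qquad i=1,\dots,16,
$$
are infinite and pairwise disjoint. We call $(x,i)$ a \emph{port} and $L_{x,i}$
its \emph{arm}.
\end{dfn}

By \eqref{eq:energy}, $e$ is a junction with positive probability. Each arm is
joined to the rest of its cluster only through $xv_i$.

Mark the vertices with probability $\varepsilon$, independently of each other
and of $\omega$; the small number $\varepsilon$ is chosen later. Let $\Jcal$ be
the set of marked junctions with no other mark within distance $2R+2$. Put
$\wh\omega=\omega\cup\{xb:x\in\Jcal\}$, and write $\wh L_{x,i}$ for the arms in
$\wh\omega$. Let $\Fcal$ be generated by $\wh\omega$, the marks, and auxiliary
i.i.d.\ labels which serve to make invariant choices.

The open neighbours of $xb$ lie in the connected set $xZ^0$. Hence changing
bits of junctions in $\Jcal$ changes no connection between other vertices, and
it does not change $\Jcal$. Consequently,
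\begin{equation}\label{eq:bits}
\text{given $\Fcal$, the bits of the junctions in $\Jcal$ are i.i.d.\
Bernoulli$(\psf)$.}
\end{equation}

Two ports $(x,i)$ and $(y,j)$ of distinct $x,y\in\Jcal$ \emph{face each other}
if $y\in L_{x,i}$ and $x\in L_{y,j}$. In that case
\begin{equation}\label{eq:nested}
L_{y,l}\subset L_{x,i}\qquad\text{for all }l\ne j\,.
\end{equation}
Indeed, $yZ^0\cup L_{y,l}$ is connected and contains $y$, and it misses
$\omega\cap xB$, which lies in $L_{y,j}\setminus yB$.

\begin{lem}\label{lem:arms}
\emph{(a)} There is an invariant, $\Fcal$-measurable partial matching of the
ports of $\Jcal$ in which partners face each other, and such that, given
$e\in\Jcal$, the expected number of matched ports of $e$ is at least $8$.

\emph{(b)} Choose four arms in $\wh\omega$ at each of $m$ junctions of $\Jcal$.
Then there are $2m$ pairwise disjoint ones among them.
\end{lem}

\begin{proof}
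For $\Kcal\subset\Jcal$, delete from $\wh\omega$ all edges with both ends in a
ball $xB$, $x\in\Kcal$. Call the resulting components \emph{$\Kcal$-pieces},
and assign each port $(x,i)$ of $\Kcal$ to the piece of $xv_i$. That piece lies
in $\wh L_{x,i}$, so distinct ports of one piece face each other. If
$\wh L_{x,i}$ contains another junction of $\Kcal$, the piece has a second
port. Otherwise the piece is the whole arm.

(a) Almost surely, every arm of every $x\in\Jcal$ contains a junction of
$\Jcal$. To see this, let each vertex divide a unit mass equally among those
$x\in\Jcal$ in its cluster for which $xZ^0$ is nearest in the cluster metric.
An arm without junctions would send infinite mass to its own junction, contrary
to the mass transport principle.

Now match ports within $\Jcal$-pieces greedily, in order of increasing distance
in $X$, with ties broken by the labels. At most one port in each piece remains
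unmatched. Let it divide a unit mass among the nearest other ports of its
piece. Every matched port receives at most $1$, so on average at least half of
the $16$ ports are matched.

(b) Let $\Kcal$ consist of the $m$ junctions. Join each of them to the
$\Kcal$-pieces of its ports. This bipartite graph has no cycles, because the
arms of a junction are disjoint. Suppose that $m'$ pieces have at least two
ports, and that these pieces have $n$ ports in total. Then $2m'\le n\le m+m'$,
so $n\le2m$. At least $2m$ of the chosen ports are therefore alone in their
pieces, and their arms are distinct pieces.
\end{proof}

\subsection{Cascades of contractions}\label{ssec:cascades}

This subsection does not involve percolation. Fix $r>0$ and $0<\kappa\le1/10$.

\begin{dfn}\label{def:cascade}
A \emph{cascade} of height $0$ is a real number, which is both its
\emph{centre} and its \emph{output}. A cascade of height $n+1$ with centre
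$c\in\R$ consists of two cascades of height $n$, with centres $c_1,c_2$, and
two real rational functions $\psi^0,\psi^1$ of two variables. On the complex
bidisc $\{|t_1-c_1|\le r,\ |t_2-c_2|\le r\}$ they must be holomorphic and
satisfy
\begin{equation}\label{eq:cascade}
|\psi^\beta-c|\le r/20\,,\qquad|\partial_l\psi^\beta|\ge\kappa\,,\qquad
|\psi^1-\psi^0|\ge\kappa\qquad\text{for all }\beta,l\,.
\end{equation}
The output is $\psi^\beta(T_1,T_2)$, where $T_1,T_2$ are the outputs of the two
smaller cascades, $\beta$ is a Bernoulli$(\psf)$ bit, and these three variables
are independent.
\end{dfn}

\begin{lem}\label{lem:fourier}
There is $C=C(r,\kappa,\psf)$, and for each $\xi\ge1$ there is
$n_0=n_0(\xi,r,\kappa)$, such that the output $T$ of every cascade of height
$n\ge n_0$ satisfies $|\Ex(e^{i\xi T})|\le C\xi^{-2}$.
\end{lem}

\begin{proof}
The positive constants $C$ and $c_0$ below depend only on $r,\kappa,\psf$, and
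we may assume that $\xi$ is large. View the cascade as a binary tree with its
root on level $0$.

\emph{Bounded distortion.} Fix the bits on the levels $0,\dots,j-1$. Then
$T=H_j(T_1,\dots,T_{2^j})$, where the $T_l$ are the outputs on level $j$. The
function $H_j$ is holomorphic on the polydisc of radius $r$ about their
centres, and for $j\ge1$ it stays there within $r/20$ of the centre of the
root.

On the polydisc $\Delta_j$ of radius $r/20$, each $\partial_lH_j$ is a product
of $j$ first derivatives of functions $\psi^\beta$. By \eqref{eq:cascade} and
Cauchy's estimate, their moduli lie in $[\kappa,1/10]$. As the argument ranges
over $\Delta_j$, the values on level $k$ vary by at most $5^{k-j}r$. The second
derivatives of the $\psi^\beta$ are bounded, so summing over $k$ gives
\begin{equation}\label{eq:distortion}
\sup_{\Delta_j}|\partial_lH_j|\le C\,\inf_{\Delta_j}|\partial_lH_j|\,.
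\end{equation}

\emph{A bit of prescribed size.} Let $0<\delta<1$ and $10^{1-n}\le\delta$. Let
$a_j$ be the value of $|\partial_1H_j|$ at the centre of $\Delta_j$. Then
$a_0=1$, $a_j\le10^{-j}$ and $a_{j+1}\ge\kappa a_j/C$. Reveal the bits level by
level until the first $j$ with $a_j\le\delta$; this decision uses only levels
$0,\dots,j-1$. Then reveal all remaining bits except the first one on level
$j$. That bit $\beta$ is still Bernoulli$(\psf)$. By \eqref{eq:cascade},
\eqref{eq:distortion} and the mean value theorem,
\begin{equation}\label{eq:onebit}
T=t+\beta d\,,\qquad\delta/C\le|d|\le C\delta\,,
\end{equation}
where $t$ and $d$ depend only on the revealed bits.

\emph{Many such bits.} Let $h=\lfloor\log\xi/(10\log(1/\kappa))\rfloor$ and
$N=2^h\ge\xi^{c_0}$. Condition on the levels $0,\dots,h-1$, and put $H=H_h$. On
$\Delta_h$ we have $\xi^{-1/10}\le|\partial_lH|\le1$. Apply \eqref{eq:onebit}
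to each of the $N$ cascades on level $h$, with $\delta$ a small constant
multiple of $1/(\xi\sup_{\Delta_h}|\partial_lH|)$. This is possible if $n$ is
large in terms of $\xi$. After conditioning, $T_l=t_l+\beta_ld_l$ with i.i.d.\
bits $\beta_l$, and
$$
|d_l|\le C\xi^{-9/10}\,,\qquad c_0\le|\vartheta_l|\le1\,,\qquad\text{where }
\vartheta_l=\xi\,\partial_lH(t)\,d_l\,.
$$
For complex $\beta=(\beta_1,\dots,\beta_N)$ define
$$
Q(\beta)=\xi H\bigl((t_l+\beta_ld_l)_l\bigr)-\xi H(t)-\sum_l\vartheta_l\beta_l\,.
$$
Cauchy's estimate along complex lines through $t$ gives
$|Q|\le C\xi\max_l|\beta_ld_l|^2$ whenever $\max_l|\beta_ld_l|\le r/4$, with a
constant independent of $N$. So $|e^{iQ}|\le C$ on the polydisc of radius
$\xi^{2/5}$. On $\{0,1\}^N$, the function $e^{iQ}$ is thus within $C\xi^{-2}$
of its Taylor polynomial of degree $4$.

That polynomial has at most $(N+1)^4$ monomials, each with a coefficient of
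modulus at most $C$ and each involving at most four bits. Also
$|\Ex(e^{i\vartheta_l\beta_l})|\le1-c_0$. Hence the conditional expectation of
$e^{i\xi T}$ has modulus at most
$$
C\xi^{-2}+C(N+1)^4(1-c_0)^{N-4}\le C'\xi^{-2}\,.\qedhere
$$
\end{proof}

\subsection{Arms with a smooth response}\label{ssec:live}

Fix a real energy $E$. All choices in this subsection may depend on it. We say
that a measure \emph{covers} an open interval if it dominates a positive
multiple of Lebesgue measure there.

\begin{pro}\label{pro:live}
For suitable $\varepsilon$, there is an invariant, $\Fcal$-measurable set of
ports of $\Jcal$, called \emph{live} ports, with the following properties.
\begin{itemize}
\item[(a)] With positive probability, $e$ has at least four live ports.
\item[(b)] Almost surely, if $L$ is the arm of a live port and $w$ is at
distance $1$ from $\wh L$, then the conditional law of $\sigma_L(w,w)$ given
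$\Fcal$ covers some interval.
\end{itemize}
\end{pro}

\begin{proof}
\emph{Step 1: one junction.} Define the \emph{response} of an arm by
$$
Y_{x,i}=\sigma_{L_{x,i}\setminus\{xv_i\}}(xv_i,xv_i)\,.
$$
Let $\Pi_l$ be the projection on $\delta_{v_l}$. Define rational functions
$W_j^\beta$ of $t=(t_l)_{l\ne j}$ by
$$
1/W_j^\beta(t)=\Bigl(P_{Z^\beta}-E-\sum_{l\ne j}t_l\Pi_l\Bigr)^{-1}(v_j,v_j)\,.
$$
If the junction $x$ has bit $\beta$, then
\begin{equation}\label{eq:diag}
1/\Gamma_\omega(xv_j,xv_j)=W_j^\beta\bigl((Y_{x,l})_{l\ne j}\bigr)-Y_{x,j}\,.
\end{equation}
At $t=(Y_{x,l})_{l\ne j}$, the inverse matrix above is the restriction of
$\Gamma_A$ to $xZ^\beta$, where $A=xZ^\beta\cup\bigcup_{l\ne j}L_{x,l}$ is
connected and admissible. By \eqref{eq:regular}, $W_j^\beta$ is holomorphic
near this point, and there
$$
\partial_lW_j^\beta=-\Gamma_A(xv_j,xv_l)^2/\Gamma_A(xv_j,xv_j)^2\ne0\,.
$$
Also $W_j^1\ne W_j^0$ at this point, by \eqref{eq:delete} with $y=xb$. The
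quantity \eqref{eq:diag} is finite and non-zero for both values of the bit.

Call $x$ \emph{$K$-tame} if, for all $j$, $l\ne j$ and $\beta$, the functions
$$
W_j^\beta-Y_{x,j}\,,\qquad\partial_lW_j^\beta\,,\qquad W_j^1-W_j^0
$$
are holomorphic, with moduli in $[1/K,K]$, on the polydisc of radius $1/K$
about $(Y_{x,l})_{l\ne j}$. Almost surely every junction is $K$-tame for some
$K$.

Let $\Prob^*=\Prob[\,\cdot\mid e\in\Jcal]$. Under $\Prob^*$ the law of $\omega$
does not depend on $\varepsilon$. So we can fix $K\ge1$, independently of
$\varepsilon$, with
\begin{equation}\label{eq:tame}
\Prob^*[e\text{ is not $K$-tame}]\le10^{-4}\,.
\end{equation}
We put $r=1/(2K)$.

\smallskip
\emph{Step 2: two junctions.} Let $(x,i)$ be matched with $(y,j)$, and write
$u=xv_i$ and $v=yv_j$. The set $M=(L_{x,i}\cap L_{y,j})\setminus\{u,v\}$ is
admissible, and is attached to the rest of the cluster only at $u$ and $v$. Put
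$$
\alpha=\sigma_M(u,u)\,,\qquad\gamma=\sigma_M(v,v)\,,\qquad\tau=\sigma_M(u,v)\,.
$$
Let $W_x$ and $W_y$ be the actual values of $W_i^\beta$ at $x$ and of
$W_j^\beta$ at $y$. With $a=\Gamma_\omega(u,u)$, $a'=\Gamma_\omega(v,v)$ and
$g=\Gamma_\omega(u,v)\ne0$, the Schur complement formula gives
\begin{equation}\label{eq:two}
\begin{pmatrix}a&g\\g&a'\end{pmatrix}^{-1}
=\begin{pmatrix}W_x-\alpha&-\tau\\-\tau&W_y-\gamma\end{pmatrix}.
\end{equation}
Compare this with \eqref{eq:diag}. If $\beta$ is the bit of $y$, we obtain
\begin{equation}\label{eq:recursion}
Y_{x,i}=\Psi^\beta\bigl((Y_{y,l})_{l\ne j}\bigr)\,,\qquad\text{where}\quad
\Psi^\beta=\alpha+\frac{\tau^2}{W_j^\beta-\gamma}\,,
\end{equation}
as well as
\begin{equation}\label{eq:small}
\tau=\frac g{aa'-g^2}\ne0\,,\qquad Y_{y,j}-\gamma=\frac{g^2}{a'(aa'-g^2)}\,.
\end{equation}
Call the port $(x,i)$ \emph{sound} if $\Psi^0$ and $\Psi^1$ are holomorphic on
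the polydisc of radius $2r$ about $(Y_{y,l})_{l\ne j}$, and satisfy there the
inequalities \eqref{eq:cascade} with $c=\alpha$.

Suppose that $x$ and $y$ are $K$-tame, so that $|a|,|a'|\in[1/K,K]$. By
\eqref{eq:small} there is $g_0=g_0(K)>0$ such that $|g|\le g_0$ implies
$|Y_{y,j}-\gamma|\le1/(2K)$ and $2K\tau^2\le r/20$. On the polydisc we then
have $1/(2K)\le|W_j^\beta-\gamma|\le2K$, and so
$$
|\Psi^\beta-\alpha|\le r/20\,,\qquad
|\partial_l\Psi^\beta|\ge\frac{\tau^2}{4K^3}\,,\qquad
|\Psi^1-\Psi^0|\ge\frac{\tau^2}{4K^3}\,.
$$
Thus the port is sound if both junctions are $K$-tame, $|g|\le g_0$ and
$\tau^2\ge4K^3\kappa$.

\smallskip
\emph{Step 3: most matched ports are sound.} Work under $\Prob^*$ with $x=e$.
If $(e,i)$ has a partner $(y,j)$, obtain $\omega'$ by resampling the bit of
$y$. Otherwise let $\omega'=\omega$. By \eqref{eq:bits}, $\omega'$ has the same
law as $\omega$. The vertex $y\ne e$ is marked, so the two configurations agree
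on any given finite set with probability tending to $1$ as $\varepsilon\to0$.
Approximating the measurable function $\omega\mapsto\Gamma_\omega(v_i,v_i)$ by
functions of finitely many coordinates, we see that
\begin{equation}\label{eq:prob}
\Gamma_{\omega'}(v_i,v_i)-\Gamma_\omega(v_i,v_i)\to0\qquad
\text{in probability as }\varepsilon\to0\,.
\end{equation}

Given $\omega$ and $\Fcal$, the bit changes with probability at least
$\min(\psf,1-\psf)$. If it does, the only change on the right of \eqref{eq:two}
is that $W_y$ moves by $s=\pm(W_j^1-W_j^0)$. The difference in \eqref{eq:prob}
is then $-s\,g^2\,\Gamma_{\omega'}(v,v)/\Gamma_\omega(v,v)$. When $y$ is
$K$-tame, its modulus is at least $g^2/K^3$. Therefore
$$
\Prob^*\bigl[(e,i)\text{ is matched, $y$ is $K$-tame, }|g|>g_0\bigr]\to0
\qquad\text{as }\varepsilon\to0\,.
$$
By \eqref{eq:tame} and mass transport, the expected number of matched ports of
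$e$ for which $e$ or $y$ is not $K$-tame is at most $32\cdot10^{-4}$. We now
fix $\varepsilon$ small, and after that $\kappa$ small, so that the expected
number of matched ports of $e$ which are not sound is at most $1/100$.

\smallskip
\emph{Step 4: the live ports.} Regard the matched pairs as the edges of a graph
on $\Jcal$. Delete an edge if one of its two ports has conditional probability
more than $1/20$, given $\Fcal$, of not being sound. By Markov's inequality and
mass transport, the expected degree of $e$ remains at least $8-40/100>6$.

Next remove all vertices of degree at most $3$, and repeat this indefinitely.
Charge every removed edge to an endpoint which is removed with it. Each vertex
is charged at most three times. If nothing survived, mass transport would bound
the expected degree by $6$. So $e$ survives with positive probability, and the
surviving graph has minimal degree at least $4$. We call the ports of its edges
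\emph{live}. This proves (a).

For a live port $(x,i)$ with partner $(y,j)$, choose three other live ports of
$y$ as its \emph{children}. By \eqref{eq:nested}, their arms are disjoint
subsets of $L_{x,i}$.

\smallskip
\emph{Step 5: responses are mostly outputs of cascades.} From here on we
condition on $\Fcal$. In \eqref{eq:recursion}, regard $\Psi^0,\Psi^1$ as
functions of the responses of the three children, with the other variables set
to their actual values. The pair $(\Psi^0,\Psi^1)$, the bit of $y$ and the
three responses depend on five disjoint sets of bits, so they are independent.

We claim that for every $n$ and every live port, the law of the response
dominates a mixture, of total mass $0.9$, of output laws of cascades of height
$n$. For $n=0$ this is trivial. Suppose that it holds for $n$. We can then
generate the three responses independently as follows. With probability $0.9$ a
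child receives a random cascade, and its response is the output of that
cascade. Otherwise its response is drawn from the remaining part of its law.

With probability $0.972$, at least two children receive cascades. In that case
select the first two. Condition on their cascades but not on their outputs, and
also on the third response and on $(\Psi^0,\Psi^1)$. Suppose that soundness
still has positive conditional probability. Outputs lie within $r/20$ of their
centres, so \eqref{eq:cascade} then holds on the bidisc of radius $r$ about the
two centres. The conditional law of $Y_{x,i}$ is thus the output law of a
cascade of height $n+1$. All this happens with probability at least
$0.972-1/20>0.9$, which proves the claim.

These mixtures are dominated by one probability measure, so they have a weak
limit point of mass $0.9$ as $n\to\infty$. By Lemma~\ref{lem:fourier} its
Fourier transform is integrable, so it has a continuous density. Hence the law
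of the response of every live port covers some interval.

\smallskip
\emph{Step 6: proof of} (b). The descendants of a live port in generation $n$
have $3^n$ disjoint arms. So there is a descendant $(y,l)$ such that
$\wh L_{y,l}$ contains no neighbour of $w$. Put $v=yv_l$ and
$L^-=(L\setminus L_{y,l})\cup\{v\}$. Then
$$
\sigma_L(w,w)=\sigma_{L^-}(w,w)+\frac{q^2\,Y_{y,l}}{1-\Gamma_{L^-}(v,v)\,Y_{y,l}}\,,
\qquad q=\sum_{u\in L^-}\mu(w^{-1}u)\,\Gamma_{L^-}(u,v)\,.
$$
The set $L^-$ is independent of $Y_{y,l}$. With positive probability it
contains a neighbour of $w$. In that case $A=L^-\cup\{w\}$ is connected and
admissible, and $q=-\Gamma_A(w,v)/\Gamma_A(w,w)\ne0$. Given such an $L^-$, the
variable $\sigma_L(w,w)$ is a non-constant real M\"obius function of $Y_{y,l}$,
so its law covers a rational interval. One of these countably many intervals
occurs with positive probability.
\end{proof}

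\subsection{Proof of Theorems \ref{thm:nonunique} and \ref{thm:ends}}
\label{ssec:end}

Let $L$ be the arm of a live port. We say that a finite set $F$
\emph{resonates} with $L$ if $F$ is disjoint from $\wh L$, exactly one vertex
$w\in F$ is adjacent to $\wh L$, and the conditional law of $\sigma_L(w,w)$
covers an open interval containing $1/\Gamma_F(w,w)$. This condition is
$\Fcal$-measurable.

\begin{lem}\label{lem:resonance}
If, with positive probability, some finite set resonates with the arm of some
live port, then \eqref{eq:tail} holds.
\end{lem}

\begin{proof}
By countability we may fix the port $(x,i)$, the set $F$ and the vertex $w$. We
have
$$
1/\Gamma_{L\cup F}(w,w)=1/\Gamma_F(w,w)-\sigma_L(w,w)\,.
$$
So for some $c>0$ and all large $t$, the probability that $F$ resonates and
$|\Gamma_{L\cup F}(w,w)|>t$ is at least $c/t$. Open $F$, and close all vertices
outside $L\cup F$ which lie in $xB$ or are adjacent to $F$. This makes
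$L\cup F$ a union of clusters. Now \eqref{eq:energy} and translation invariance
give \eqref{eq:tail}.
\end{proof}

In both proofs we fix a connected set $A$ and a real energy $E\in\Sigma(A)$.
After discarding a null set of energies, the conclusion of
Lemma~\ref{lem:dense} holds at $E$ for every connected set $A\cup\pi$ with
$\pi$ finite, and for each of its vertices $w$. By Lemmas \ref{lem:tail} and
\ref{lem:resonance}, it suffices to find a resonating set with positive
probability.

\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
Let $A$ be periodic. A fine resonance needs a large part of $A$, and the arm
must avoid that part. The point is to keep the interval covered by the arm from
shrinking as the part grows.

Let $\lambda>0$ be the probability in Proposition~\ref{pro:live}(a). By
non-amenability there is $D$ such that the $D$-neighbourhood of every finite
non-empty $F_0\subset\GG$ satisfies
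\begin{equation}\label{eq:expand}
\tfrac12\lambda\,|B(F_0,D)|>2(|S|+1)\,|F_0|\,.
\end{equation}
Call $x\in\Jcal$ \emph{$\delta$-good} if it has at least four live ports and
if, for each of their arms $L$ and each $w\in B(x,D+R)$ at distance $1$ from
$\wh L$, the conditional law of $\sigma_L(w,w)$ covers an interval of length
$\delta$ in $[-1/\delta,1/\delta]$. By Proposition~\ref{pro:live}(b), we can
fix $\delta>0$ such that $e$ is $\delta$-good with probability at least
$\lambda/2$.

Consider walks $\pi$ of length at most $D+R$ from a vertex $w$ to a vertex
$a\in A$. By (iii) of Definition~\ref{def:periodic}, the vertices of $A$ on or
next to $\pi$ have bounded distance from $a$ in $A$. By (ii), the weighted
graphs $A\cup\pi$, with $A,\pi,w,a$ distinguished, then fall into finitely many
isomorphism classes. So Lemma~\ref{lem:dense} provides one $n$ with the
following property.
\begin{equation}\label{eq:mesh}
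\parbox{.85\linewidth}{For every such $\pi$, each open interval of length
$\delta$ in $[-1/\delta,1/\delta]$ contains $1/\Gamma_F(w,w)$ for some $F$ with
$w\in F\subset\pi\cup B_A(a,n)$.}
\end{equation}
Here $B_A$ refers to the graph metric of $A$.

Since $A$ is amenable, there is a finite non-empty $F_0\subset A$ such that
$F_1=B_A(F_0,n)$ has at most $2|F_0|$ elements. By \eqref{eq:expand}, the
expected number of $\delta$-good junctions in $B(F_0,D)$ exceeds $|B(F_1,1)|$.
By Lemma~\ref{lem:arms}(b), with positive probability one of these junctions
has a live port $(x,i)$ whose arm $\wh L$ misses $B(F_1,1)$.

Take a walk of length at most $D+R$ from $xv_i$ through $x$ to a vertex
$a\in F_0$. Let $w$ be its last vertex within distance $1$ of $\wh L$, and let
$\pi$ be the part of the walk from $w$ to $a$. Then $\pi\cup F_1$ is disjoint
from $\wh L$, and $w$ is its only vertex adjacent to $\wh L$. As $x$ is
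$\delta$-good, \eqref{eq:mesh} supplies a resonating set. This proves the main
statement.

For (a), take for $A$ a two-way infinite geodesic, which exists in every
infinite Cayley graph. It is an induced path with constant weights $1/|S|$. So
it is periodic, and $\Sigma(A)$ is $[-2/|S|,2/|S|]$ up to a null set.

For (b), let $g$ have infinite order and put $A=\bigcup_{j\in\Z}g^jB(e,m)$,
with $m$ so large that $g\in B(e,m)$. This set is connected, and
$\langle g\rangle$ acts freely on it with finitely many orbits, so it is
periodic. The Fourier transform decomposes $P_A$ into finite Hermitian matrices
which depend analytically on $\vartheta\in\R/2\pi\Z$. Since $A$ is connected,
the Perron--Frobenius theorem shows that their largest eigenvalue is simple at
$\vartheta=0$ and has a strict maximum there. This non-constant analytic branch
gives an interval in $\Sigma(A)$, up to a null set, with right endpoint
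$\|P_A\|$. Finally $\|P_{B(e,m)}\|\le\|P_A\|\le\rho$, and the left side tends
to $\rho$ as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ends}]
Choose a finite set $V$ such that $X\setminus V$ has at least two infinite
components. We first recall why non-uniqueness holds. By Fatou's lemma, each
infinite component has infinitely many vertices in infinite clusters with
probability at least $\theta(\psf)$. By the Harris inequality, this holds for
two components simultaneously with positive probability. If the infinite
cluster were unique, closing $V$ would then produce two infinite clusters,
contrary to \eqref{eq:energy}.

By Stallings' theorem, $\GG$ has an element of infinite order. So
Theorem~\ref{thm:nonunique}(b) shows that the absolutely continuous part is
non-zero.

Now let $A$ be arbitrary. Up to a null set, $\Sigma(A)$ is the union of the
sets $\Sigma(A')$ over the components $A'$ of $A\setminus V$. We may thus
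assume that $A$ is connected and lies in one component of $X\setminus V$. Let
$U$ be another component which is infinite.

The expected number of junctions $x$ with $xB\subset U$ and at least four live
ports is infinite. By Lemma~\ref{lem:arms}(b), with positive probability one of
them has a live port whose arm $\wh L$ misses $V$. Then $\wh L\subset U$, so
$\wh L$ has distance at least $2$ from $A$. Take a path from $\wh L$ to $A$,
let $w$ be its last vertex adjacent to $\wh L$, and let $\pi$ be the part from
$w$ on. By Proposition~\ref{pro:live}(b), and Lemma~\ref{lem:dense} applied to
$A\cup\pi$, some finite subset of $A\cup\pi$ resonates with $L$.
\end{proof}

\section{Bond percolation and lamps on the edges}\label{sec:bond}

\subsection{Bond percolation}

Now let $\omega$ be the subgraph formed by the open edges of Bernoulli bond
percolation. For a subgraph $A$, not necessarily induced, $P_A$ keeps the
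weights $\mu(x^{-1}y)$ on the edges of $A$ only. The set $\Sigma(A)$, the
measure $\msf_\psf$ and periodic subgraphs are defined as before.

\begin{thm}\label{thm:bond}
Theorems \ref{thm:nonunique} and \ref{thm:ends} hold for bond percolation, with
subgraphs in place of subsets.
\end{thm}

\begin{proof}
Finite modifications now concern edges, and closing a vertex means closing its
edges. Let $Z^0$ consist of the vertices and edges of the $16$ geodesics, and
obtain $Z^1$ by adding one edge from $Z^0$ to $b$. At a junction $x$ we require
that the open edges with both ends in $xB$ are those of $xZ^\beta$. The arm
$L_{x,i}$ is the component of $xv_i$ after these edges are deleted. A bit thus
adds or removes a pendant vertex, so \eqref{eq:bits} holds.

In Steps 1 and 2 of Proposition~\ref{pro:live}, the sums defining $\sigma$ run
over open edges. When a vertex $w$ is attached to an arm $L$, we use all edges
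of $X$ between $w$ and $L$. In Lemma~\ref{lem:resonance} we open these edges
and those of $F$, and close all other edges which meet $F$ or have both ends in
$xB$. With these conventions, every step of Section~\ref{sec:proofs} applies as
written.
\end{proof}

\subsection{Lamps on the edges}

Place a lamp with states in $\HH$ on each edge of $X$, and let the walker
randomize the lamp on every edge that is crossed. By \cite[\S3]{LNW}, the
Plancherel measure of this random walk is the integrated density of states of
bond percolation with parameter $1/|\HH|$.

\begin{cor}\label{cor:nonamenable}
If $\mu$ is uniform on $S$ and $|S|\rho<|\HH|\le|S|(1-\rho)$, then the walk
with lamps on the edges has absolutely continuous spectrum on
$[-2/|S|\,,\,2/|S|]$. Every finitely generated non-amenable group admits such
$S$ and $\HH$.
\end{cor}

\begin{proof}
The edge isoperimetric constant $h$ of $X$ is at least $|S|(1-\rho)$, and the
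critical parameter of bond percolation is at most $1/(h+1)$, see {\sc Benjamini
and Schramm}~\cite{BS} and \cite[Chapter 6]{LP}. So there are infinite
clusters. Uniqueness is excluded as in Corollary~\ref{cor:window}, and
Theorem~\ref{thm:bond} applies.

By {\sc Thom}~\cite{Th}, a non-amenable group has finite symmetric subsets $S$
with arbitrarily small $\rho$. Since $|S|\ge\rho^{-2}$, removing $e$ and adding
a fixed generating set keeps $\rho$ small. Once $\rho<1/4$, the stated range
contains an integer larger than $1$.
\end{proof}

\section{Final remarks}\label{sec:final}

\subsection{A unique infinite cluster}
One expects an absolutely continuous part whenever $\theta(\psf)>0$ and
$\psf<1$. We have proved this for groups with infinitely many ends, but not
when the infinite cluster is unique. In particular, our results say nothing
about amenable groups. Without disjoint arms, the Green function no longer
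factorizes as in \eqref{eq:recursion}. In the non-uniqueness phase, the only
case left open is a non-uniform $\mu$ on a torsion group, where we do not know
a periodic set with absolutely continuous spectrum.

\subsection{Singular continuous spectrum}
Our argument discards a null set of energies at the outset. It therefore cannot
exclude an additional singular continuous part.

\subsection{Arbitrary $\psf$}
The theorems do not require $1/\psf$ to be an integer. For example, by {\sc
Hutchcroft}~\cite{Hu}, bond percolation has a non-uniqueness phase on every
Cayley graph of a non-elementary hyperbolic group. Theorem~\ref{thm:bond}
applies throughout that phase, for every $\mu$.

\subsection{Individual clusters}
The absolutely continuous spectrum found here belongs to the lamplighter
operator and to the averaged measure $\msf_\psf$. It need not be present in any
single cluster. Indeed, {\sc Becker and Oltman}~\cite{BO} show that slightly
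supercritical clusters on regular trees almost surely have purely singular
spectrum.

\end{document}
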